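\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Nm}{N}

\theoremstyle{plain}
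\newtheorem{thm}{Theorem}[section]
\newtheorem{problem}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\title{On Artin twists of modular L-functions and Eisenstein congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an Artin representation $\rho$, one expects the central value of $L(f\otimes\rho,s)$ to be non-zero for infinitely many newforms $f$ of fixed weight and prime level. The method of moments gives this only when $\rho$ has very small dimension. We prove it for every totally even $\rho$ in weights $k\equiv 0 \pmod 4$ and for every totally odd $\rho$ in weights $k\equiv 2\pmod 4$, for a set of levels of positive density. There is no restriction on the dimension or the image of $\rho$, and $\rho$ is not assumed to be automorphic. In particular, for every totally real field $F$ there are infinitely many newforms of prime level whose base change to $F$ has non-zero central value. The proof combines Eisenstein congruences, Fontaine--Laffaille theory and Waldspurger's theorem on toric periods.
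\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section_introduction}

This paper establishes the non-vanishing, in the level aspect, of central values of modular L-functions twisted by a totally even or totally odd Artin representation of arbitrary dimension. Remarks \ref{rem_comparison} and \ref{rem_limits} compare our theorem with earlier results and explain what it leaves open.

Let $k\geq 2$ be an even integer, let $N$ be a prime and let $f\in S_k(\Gamma_0(N))$ be a newform. Its $N$th Fourier coefficient is $a(f)N^{k/2-1}$ for a sign $a(f)\in\{\pm1\}$. If $\rho$ is an Artin representation of $\Gal(\overline{\Q}/\Q)$, we write $L(f\otimes\rho,s)$ for the L-function of the tensor product of $\rho$ with the Galois representations attached to $f$. Its central point is $s=k/2$. When $\rho$ is induced from the trivial character of a number field $F$, this is the L-function $L(f/F,s)$ of $f$ over $F$.

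\begin{problem}\label{main_problem}
Given $\rho$ and $k$, show that for infinitely many primes $N$ there is a newform $f\in S_k(\Gamma_0(N))$ such that $L(f\otimes\rho,s)$ is holomorphic and non-zero at $s=k/2$.
\end{problem}

For reducible $\rho$ this is a problem of simultaneous non-vanishing. For $k=2$ it is the analytic side of the search for quotients of $J_0(N)$ of rank zero over a given number field. The usual approach, initiated by Duke \cite{Duke}, is to compute moments. Kowalski--Michel--VanderKam treated in this way base changes to cyclic fields of low degree \cite{KMV1} and twists by a cusp form on $\GL_2$ \cite{KMV2}. A representative result is the following.

\begin{thm}[Michel--VanderKam \cite{MV}]\label{thm_MV}
Let $\chi_1,\chi_2,\chi_3$ be distinct primitive complex Dirichlet characters satisfying the technical conditions of \cite{MV}. As the prime $N$ tends to infinity, the product $\prod_{i=1}^3L(f\otimes\chi_i,1)$ is non-zero for a positive proportion of the newforms $f\in S_2(\Gamma_0(N))$.
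\end{thm}

See also \cite{Khan} for twists by a form on $\GL_3$, and \cite{BLM} for twists by a form on $\GL_4$ in the spectral aspect. The conductor of $f\otimes\rho$ has size $N^{\dim\rho}$, while the family has only $O(N)$ members. This confines the method to small values of $\dim\rho$.

Put $\varepsilon=(-1)^{k/2}$. We say that $\rho$ \emph{has sign $\varepsilon$} if complex conjugation acts on it as the scalar $\varepsilon$. Such a $\rho$ factors through $\Gal(K/\Q)$, where $K$ is a finite Galois extension of $\Q$ which is totally real if $\varepsilon=1$ and CM if $\varepsilon=-1$. Fix such a field $K$. Let $F$ be its maximal totally real subfield, and let $\chi$ be the character of $\Gal(K/F)$ which is trivial if $K=F$ and quadratic otherwise. Then
$$R_K:=\Ind_F^{\Q}\chi$$
is the part of sign $\varepsilon$ of the regular representation of $\Gal(K/\Q)$.

\begin{thm}\label{main_thm}
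There is a constant $C=C(K,k)$ with the following property. Let $N>C$ be a prime and let $a\in\{\pm1\}$. Assume that:
\begin{enumerate}
\item\label{hyp_frob} $a$ is not an eigenvalue of $\Frob_N$ on $R_K$;
\item\label{hyp_two} if $k=2$, then $a=1$ and $N-1$ has a prime factor greater than $C$.
\end{enumerate}
Then there is a newform $f\in S_k(\Gamma_0(N))$ with $a(f)=a$ such that, for \emph{every} representation $\rho$ of $\Gal(K/\Q)$ of sign $\varepsilon$, the function $L(f\otimes\rho,s)$ extends meromorphically to $\C$ and is holomorphic and non-zero at $s=k/2$. The same holds for all the Galois conjugates of $f$.
\end{thm}

Hypothesis (\ref{hyp_frob}) holds with $a=-\varepsilon$ whenever $\Frob_N$ is the complex conjugation of $K$ (the identity if $K$ is real). Hypothesis (\ref{hyp_two}) removes only $O((\log X)^C)$ primes $N\leq X$. Thus Problem \ref{main_problem} is solved for all $\rho$ of sign $(-1)^{k/2}$, with a set of levels of positive density. If $\rho$ has the opposite sign, one may twist it by the quadratic character of conductor $3$, which yields newforms of level $9N$.

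\begin{cor}\label{cor_real}
Let $F$ be any totally real field, and let $k$ be divisible by $4$. For every sufficiently large prime $N$ whose residue degrees in $F$ are all odd, there is a newform $f\in S_k(\Gamma_0(N))$ with $L(f/F,k/2)\neq0$. If $F/\Q$ is Galois of odd degree, this holds for every sufficiently large prime $N$.
\end{cor}

\begin{cor}\label{cor_BSD}
Let $K$ be any CM field, with maximal totally real subfield $F$. For a set of primes $N$ of positive density, $J_0(N)$ has a $\Q$-simple quotient $A$ whose quadratic twist $A^K$ by $K/F$ satisfies $L(A^K/F,1)\neq0$. The Mordell--Weil and Tate--Shafarevich groups of $A^K$ over $F$ are then finite.
\end{cor}

Taking $K=F(\sqrt{-1})$, we obtain for each totally real field $F$ infinitely many simple abelian varieties over $\Q$ which have analytic and algebraic rank zero over $F$.

\begin{rem}\label{rem_comparison}
Two special cases of Theorem \ref{main_thm} can be reached by Eisenstein congruences on the modular curve itself. For sums of Dirichlet characters of the appropriate parity, one has the congruence formula of Mazur \cite{Mazur79} and its extensions \cite{Vatsal,HeumannVatsal}. For $k=2$ and $\rho$ induced from an unramified totally odd character of a real quadratic field, the central value is computed modulo an Eisenstein prime by Lecouturier \cite[\S 3.3]{Lecouturier}, using closed geodesics and \cite{DHRV}. We know of no earlier result for general $\rho$.

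The closest work over totally real fields is that of Hirano \cite{Hirano}. He deduces congruences between L-values from a congruence between a Hilbert cusp form and an Eisenstein series. The idea of using integral $p$-adic Hodge theory for this purpose is found there, and over $\Q$ in \cite{FaltingsJordan,Vatsal}. His theorem assumes parallel weight two, narrow class number one, a twisting character whose conductor is divisible by the level, and the torsion-freeness of several cohomology groups. It therefore cannot be applied to the base changes that concern us. Our Theorem \ref{thm_hilbert} needs none of these hypotheses.
\end{rem}

\begin{rem}\label{rem_limits}
We do not treat representations on which complex conjugation has both eigenvalues. Moreover, we obtain one Galois orbit of newforms at each level, and not a positive proportion of forms as in Theorem \ref{thm_MV}. Some hypothesis on $\Frob_N$ is unavoidable. Indeed, if $\psi$ is a quadratic Dirichlet character of sign $\varepsilon$ and conductor prime to $N$, the root number of $f\otimes\psi$ is $-a(f)\psi(N)$. So (\ref{hyp_frob}) is necessary when $K$ is multiquadratic.
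\end{rem}

To describe the method, suppose that $k=2$ and $d=[F:\Q]\geq2$. Let $p$ be a large prime factor of $N-1$. By Mazur \cite{Mazur77}, some newform $f$ of level $N$ is Eisenstein modulo a prime $\pi$ above $p$. Its base change $\bff$ to $F$ is congruent to a Hilbert Eisenstein series $\bE_{\fn}$ of level $\fn=N\cO_F$. One would like to conclude that the periods of $\bff$ are congruent to those of $\bE_{\fn}$. Over $\Q$ this follows from multiplicity one modulo $p$, which is not available over $F$.

A weaker statement suffices. Let $H$ be the integral cohomology of the Hilbert modular variety in degree $d$, modulo torsion. Let $H_{\bE}$ and $H_{\bff}$ be the submodules on which the Hecke operators act as on $\bE_{\fn}$ and on $\bff$. We prove that
\begin{equation}\label{intro_inclusion}
H_{\bE}\subset H_{\bff}+\pi H .
\end{equation}
In de Rham cohomology this inclusion simply restates the congruence. It expresses the vanishing of a morphism, so it passes through the Fontaine--Laffaille functor.

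We then integrate (\ref{intro_inclusion}) over a compact cycle attached to an auxiliary totally real quadratic extension of $F$. Compactness removes all difficulties at the boundary. Both the cycle and the Eisenstein class come from level one, so the Eisenstein period equals $2^rb$, where $r$ is the number of primes dividing $\fn$ and $b$ is a non-zero integer \emph{independent of $N$}. For large $p$ this is a unit. Hence a class in $H_{\bff}$ has non-zero period, and Waldspurger's theorem gives $L(f\otimes R_K,1)\neq0$. An argument with Heilbronn characters passes from $R_K$ to its constituents.

Section \ref{section_hilbert} takes place over a totally real field and ends with the non-vanishing criterion, Theorem \ref{thm_hilbert}. In Section \ref{section_proof} we construct $f$, treat $R_K$ (\S\ref{subsection_regular}), treat a general $\rho$ (\S\ref{subsection_general}), and deduce the two corollaries.

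\section{Eisenstein congruences and toric periods}\label{section_hilbert}

Throughout this section, $F$ is a totally real field of degree $d\geq2$, with ring of adeles $\A=F_\infty\times\A_f$, and $k\geq2$ is even. We fix a character $\chi$ of $F^\times\backslash\A^\times$ such that $\chi^2=1$ and
\begin{equation}\label{eq_parity}
\chi_v(-1)=(-1)^{k/2}\quad\text{for every real place } v .
\end{equation}
We let $G=\PGL_2$ over $F$. The letter $\fn$ denotes a squarefree ideal of $\cO_F$, prime to $3$ and to the conductor of $\chi$.

\subsection{Hilbert modular forms}

Let $U_0(\fn)\subset G(\widehat{\cO}_F)$ be the subgroup of matrices which are upper triangular modulo $\fn$. Let $M_k(\fn)$ be the space of holomorphic Hilbert modular forms of parallel weight $k$, level $U_0(\fn)$ and trivial central character. We regard them as functions on $G(F)\backslash G(\A)$. A form $\phi$ has a Fourier coefficient $c(\fm,\phi)$ for each non-zero integral ideal $\fm$, and a constant term for each narrow ideal class. We normalise these, and the Hecke operators $T_{\fl}$, as in \cite{Shimura} and \cite[\S 2]{DDP}.

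For a prime $\fq\mid\fn$ with uniformizer $\varpi_{\fq}$, consider the elements
$$\eta_{\fq}=\begin{pmatrix}1&0\\0&\varpi_{\fq}\end{pmatrix},\qquad W_{\fq}=\begin{pmatrix}0&1\\ \varpi_{\fq}&0\end{pmatrix}$$
of $G(F_{\fq})$, acting by right translation. For $\fd\mid\fn$, let $\eta_{\fd}$ and $W_{\fd}$ be the corresponding products over $\fq\mid\fd$. The $W_{\fd}$ are the Atkin--Lehner involutions of $M_k(\fn)$. If $\phi$ has level one, then $W_{\fd}\phi=\eta_{\fd}\phi$. In that case
$$c(\fm,W_{\fd}\phi)=\Nm(\fd)^{k/2}c(\fm\fd^{-1},\phi),$$
and the constant terms of $W_{\fd}\phi$ are those of $\phi$, permuted and multiplied by $\Nm(\fd)^{k/2}$.

Let $\bE\in M_k(1)$ be the Eisenstein series with $c(\fm,\bE)=\sum_{\fd\mid\fm}\Nm(\fd)^{k-1}$. It is holomorphic also for $k=2$, because $d\geq2$. All its constant terms equal $2^{-d}\zeta_F(1-k)$ (see \cite[Proposition 2.1]{DDP}). Define
$$\bE_{\fn}=\prod_{\fq\mid\fn}\bigl(1+\chi(\fq)W_{\fq}\bigr)\bE\in M_k(\fn).$$
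This form has eigenvalue $1+\Nm(\fl)^{k-1}$ for $T_{\fl}$ if $\fl\nmid\fn$, and eigenvalue $\chi(\fq)$ for $W_{\fq}$. We have
\begin{equation}\label{eq_dirichlet}
\sum_{\fm}\frac{c(\fm,\bE_{\fn})}{\Nm(\fm)^{s}}=\zeta_F(s)\,\zeta_F(s-k+1)\prod_{\fq\mid\fn}\bigl(1+\chi(\fq)\Nm(\fq)^{k/2-s}\bigr),
\end{equation}
and all the constant terms of $\bE_{\fn}$ equal
\begin{equation}\label{eq_constant}
2^{-d}\zeta_F(1-k)\prod_{\fq\mid\fn}\bigl(1+\chi(\fq)\Nm(\fq)^{k/2}\bigr).
\end{equation}

\subsection{Cohomology}

Let $X=(\C\smallsetminus\R)^d$, and consider the orbifold
$$Y(\fn)=G(F)\backslash\bigl(X\times G(\A_f)/U_0(\fn)\bigr).$$
Let $V$ be the representation of $\Res_{F/\Q}G$, defined over $\Q$, whose complexification is
$$V_{\C}=\bigotimes_{\tau:F\to\R}\bigl(\Sym^{k-2}\otimes{\det}^{1-k/2}\bigr).$$
Through the action of $G(F)$ it defines a local system on $Y(\fn)$. The operators $T_{\fl}$ and $W_{\fq}$ act on $H^d(Y(\fn),V)$ by the same right translations as on modular forms. A form $\phi\in M_k(\fn)$, viewed as a holomorphic function $\phi(z,g)$ on $X\times G(\A_f)$, gives a closed $V_{\C}$-valued differential form
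$$\omega_\phi=\phi(z,g)\prod_\tau(X_\tau-z_\tau Y_\tau)^{k-2}\,dz_\tau .$$
The map $\phi\mapsto[\omega_\phi]$ is Hecke equivariant. The $2^d$ \emph{partial conjugations} of $X$, which conjugate some of the coordinates $z_\tau$, commute with $G(F)$ and so act on cohomology.

We use the following description of cohomology (\cite{Harder}; see also \cite[Chapter III]{Freitag} for $k=2$). The Hecke module $H^d(Y(\fn),V_{\C})$ is the direct sum of three pieces.
\begin{itemize}
\item The cuspidal part is spanned by the partial conjugates of the classes $[\omega_\phi]$ with $\phi$ cuspidal.
\item The Eisenstein part is isomorphic to the space of Eisenstein series in $M_k(\fn)$.
\item The universal part is zero unless $k=2$. It is spanned by invariant differential forms on the connected components, and $G(\A_f)$ acts on it through characters $\xi\circ\det$ with $\xi^2=1$.
\end{itemize}
In the next lemma, eigenspaces are taken for all the $W_{\fq}$ and for the $T_{\fl}$ with $\fl$ outside any given finite set containing the primes dividing $\fn$.

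\begin{lem}\label{lem_eigenspaces}
\begin{enumerate}
\item\label{eigen_cusp} If $\bff\in M_k(\fn)$ is a cuspidal newform of level $\fn$, its eigenspace in $H^d(Y(\fn),V_{\C})$ is spanned by the partial conjugates of $[\omega_{\bff}]$.
\item\label{eigen_eis} Assume that
\begin{equation}\label{eq_star}
k>2,\quad\text{or}\quad\chi(\fq)=-1\text{ for some }\fq\mid\fn .
\end{equation}
Then the eigenspace of $\bE_{\fn}$ in $H^d(Y(\fn),V_{\C})$ has dimension one.
\end{enumerate}
\end{lem}

\begin{proof}
By strong multiplicity one, a cuspidal system of eigenvalues does not occur in the other two pieces, and a newform spans its eigenspace in $M_k(\fn)$. This proves (\ref{eigen_cusp}), and shows that the cuspidal part does not contribute to (\ref{eigen_eis}).

On a universal class of character $\xi\circ\det$, the operator $T_{\fl}$ acts by $\xi(\fl)(1+\Nm(\fl))$ and $W_{\fq}$ acts by $\xi(\fq)$. The eigenvalues of $\bE_{\fn}$ would force $\xi=1$, and then $\chi(\fq)=1$ for all $\fq\mid\fn$. This is excluded by (\ref{eq_star}).

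As $\fn$ is squarefree, the Eisenstein series in $M_k(\fn)$ have a basis $W_{\fd}\bE_\xi$. Here $\fd\mid\fn$, $\xi$ is a character of the narrow class group, and $\bE_\xi$ is the level one series with eigenvalues $\xi(\fl)+\xi(\fl)^{-1}\Nm(\fl)^{k-1}$. Only $\xi=1$ gives the required eigenvalues. The span of the $W_{\fd}\bE$ is the regular representation of the group of Atkin--Lehner involutions, so each system of signs occurs in it once.
\end{proof}

\subsection{Congruences between cohomology classes}\label{subsection_congruences}

Fix a lattice $\Lambda\subset V$ such that $\widehat\Lambda=\Lambda\otimes\widehat{\Z}$ is stable under $G(\widehat{\cO}_F)$. We also write $\Lambda$ for the local system on $Y(\fn)$ whose fibre at $(x,g)$ is $V\cap g\widehat\Lambda$.

Let $p$ be a prime which is prime to $\fn$, and fix an isomorphism $\C\simeq\overline{\Q}_p$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\pi$. Let $M_k(\fn,\cO)$ be the module of forms whose Fourier coefficients and constant terms lie in $\cO$. Two forms in this module are \emph{congruent} if their difference lies in $\pi M_k(\fn,\cO)$. Put
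$$H=H^d(Y(\fn),\Lambda\otimes\cO)/\text{torsion}.$$
Let $\T$ be the polynomial algebra over $\cO$ on the symbols $T_{\fl}$ for $\fl\nmid3p\fn$ and $W_{\fq}$ for $\fq\mid\fn$. It acts on $H$ and on $M_k(\fn,\cO)$.

We recall some facts from \cite{FL}. The finitely generated Fontaine--Laffaille modules $M$ over $\Z_p$ with $\Fil^0M=M$ and $\Fil^{p-1}M=0$ form an abelian category. Kernels and cokernels are those of the underlying modules, and each $\Fil^iM$ is a direct summand of $M$. There is an exact, fully faithful, covariant functor $\mathbf V$ from this category to $\Z_p$-linear representations of $\Gal(\overline{\Q}_p/\Q_p)$, and it preserves ranks. Set $w=d(k-1)$.

\begin{thm}[Faltings]\label{thm_comparison}
There is a constant $C_0=C_0(F,k)$ such that, if $p>C_0$, there is a torsion-free Fontaine--Laffaille module $M$, on which $\T$ acts by endomorphisms, with isomorphisms of $\T$-modules
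$$\mathbf V(M)\simeq H\qquad\text{and}\qquad\Fil^wM\simeq M_k(\fn,\cO).$$
\end{thm}

\begin{proof}
This is the comparison theorem \cite[Theorem 5.3]{Faltings}, applied to Hilbert modular varieties as in \cite{Dimitrov} (see also \cite{Hirano} for $k=2$). We recall the statement, in order to check that $C_0$ does not depend on $\fn$.

Assume that $p>w+1$ and that $p$ is unramified in $F$. Let $\mathcal Y$ be the fine moduli scheme over $\Z_p$ of polarized Hilbert--Blumenthal abelian varieties with a $\Gamma_0(\fn)$-structure and a full level $3$ structure. The polarization module runs through representatives, prime to $p$, of the narrow class group. Let $\overline{\mathcal Y}$ be a smooth toroidal compactification. Let $\mathcal V$ be the canonical extension of $\bigotimes_\tau\Sym^{k-2}\mathcal H^1_{\mathrm{dR},\tau}$, formed from the universal abelian scheme. The comparison theorem says that the logarithmic de Rham cohomology $H^d_{\mathrm{dR}}(\overline{\mathcal Y},\mathcal V)$, with its Hodge filtration, is a Fontaine--Laffaille module with weights in $[0,w]$. Its image under $\mathbf V$ is the \'etale cohomology of $\mathcal Y_{\overline{\Q}_p}$ with coefficients in the corresponding $\Z_p$-sheaf. Outside finitely many $p$, depending only on $F$ and $k$, this sheaf is $\Lambda\otimes\Z_p$ up to a Tate twist.

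The step $\Fil^w$ of the logarithmic de Rham complex is the single sheaf
$$\underline\omega^{k-2}\otimes\Omega^d(\log)\simeq\underline\omega^{k},$$
placed in degree $d$. Hence $\Fil^w$ of the cohomology is the module of geometric modular forms of weight $k$.

The comparison is functorial, and the prime-to-$p$ Hecke translations extend to the compactifications after refining the cone decompositions. So these identifications are Hecke equivariant on the torsion-free quotients. Our normalisation of the Hecke action differs from the geometric one by a power of $|\det|$, which is a $p$-adic unit and is the same on both sides.

Finally, $Y(\fn)$ is obtained from $\mathcal Y(\C)$ by three successive quotients by finite groups. These are the group of totally positive units modulo squares of units congruent to $1$ modulo $3$, the group $\GL_2(\cO_F/3)$, and the class group of $F$. Their orders do not depend on $\fn$, and we take $C_0$ larger than all of them. We tensor with $\cO$, divide by torsion, and take the invariants under these groups, which form a direct summand. The result is $M$. The $q$-expansion principle identifies $\Fil^wM$ with $M_k(\fn,\cO)$.
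\end{proof}

For an ideal $\fa$ of $\T$ and a $\T$-module $P$, let $P[\fa]$ be the submodule killed by $\fa$.

\begin{prop}\label{prop_inclusion}
Assume that $p>C_0$ and that (\ref{eq_star}) holds. Let $\bff$ be a normalised cuspidal newform of level $\fn$ which is congruent to $\bE_{\fn}$. Let $\fa$ and $\fb$ be the annihilators of $\bff$ and of $\bE_{\fn}$ in $\T$. Then
$$H[\fb]\subset H[\fa]+\pi H .$$
\end{prop}

\begin{proof}
Let $M$ be as in Theorem \ref{thm_comparison}. The images of $\fa$ and $\fb$ in $\mathrm{End}(M)$ are finitely generated $\cO$-modules. So $M[\fa]$ and $M[\fb]$ are kernels of morphisms from $M$ to a finite direct sum of copies of $M$. They are therefore Fontaine--Laffaille modules, and by exactness $\mathbf V$ sends them to $H[\fa]$ and $H[\fb]$. It follows that $\mathbf V$ sends the natural morphism
$$u:M[\fb]\longrightarrow M/(M[\fa]+\pi M)$$
to the natural map $H[\fb]\to H/(H[\fa]+\pi H)$. It is enough to prove that $u=0$.

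By Lemma \ref{lem_eigenspaces} (\ref{eigen_eis}), $H[\fb]$ has rank one over $\cO$. Hence so does $M[\fb]$. It contains $\bE_{\fn}\in\Fil^wM$. Since $c(\cO_F,\bE_{\fn})=1$, this element is not divisible by $\pi$ in $\Fil^wM$. Since $M/\Fil^wM$ is torsion-free, it is not divisible by $\pi$ in $M$ either. Therefore $M[\fb]=\cO\,\bE_{\fn}$. Now $\bff\in M[\fa]$ and $\bE_{\fn}-\bff\in\pi\Fil^wM$, so $u(\bE_{\fn})=0$.
\end{proof}

\subsection{Toric cycles}

Fix a totally real quadratic extension $F'$ of $F$. Identify $F'$ with the space $F^2$ of row vectors in such a way that $1$ corresponds to $(0,1)$. Multiplication then embeds the torus $T=F'^\times/F^\times$ in $G$. Choose $g_\infty\in\GL_2(F_\infty)$ such that $g_\infty^{-1}T(F_\infty)g_\infty$ is the diagonal torus. The character $\Omega=\chi\circ\Nm_{F'/F}$ is the restriction of $\chi\circ\det$ to the compact group $T(F)\backslash T(\A)$. For an automorphic form $\phi$ on $G$, set
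$$P(\phi)=\int_{T(F)\backslash T(\A)}\phi(tg_\infty)\,\Omega(t)\,dt .$$

\begin{thm}[Waldspurger \cite{Waldspurger}]\label{thm_waldspurger}
Let $\bff\in M_k(\fn)$ be a cuspidal newform, and let $\chi'$ be the quadratic character attached to $F'/F$. If $P$ does not vanish on the automorphic representation generated by $\bff$, then
$$L(\bff\otimes\chi,k/2)\,L(\bff\otimes\chi\chi',k/2)\neq0 .$$
\end{thm}

For the Eisenstein series we use Hecke's integral formula (see \cite{Wielonsky}). This is where the parity condition (\ref{eq_parity}) is needed.

\begin{lem}\label{lem_hecke}
There is $g\in G(\A_f)$ such that $P(g\bE)\neq0$.
\end{lem}

\begin{proof}
Put $m=k/2$, and let $B\subset G$ be the upper triangular subgroup. For a Schwartz function $\Phi=\Phi_\infty\otimes\Phi_f$ on $\A^2$, let
$$u_\Phi(h,s)=|\det h|^s\int_{\A^\times}\Phi\bigl((0,z)h\bigr)|z|^{2s}\,d^\times z,\qquad \mathcal E_\Phi(h,s)=\sum_{\gamma\in B(F)\backslash G(F)}u_\Phi(\gamma h,s).$$
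At each real place we take $\Phi_v(x,y)=(x+iy)^k\exp(-x^2-y^2)$. The series $\mathcal E_\Phi$ is then regular at $s=m$. For $k=2$ this value is defined by analytic continuation, and there is no pole because the weight is non-zero.

The finite part of $u_\Phi(\cdot,m)$ lies in the normalised induced representation
$$\Ind_{B(\A_f)}^{G(\A_f)}\bigl(|\cdot|^{(k-1)/2},|\cdot|^{-(k-1)/2}\bigr).$$
This representation is generated by its spherical vector. Indeed, its local components are irreducible if $k>2$, and have the trivial representation as their unique irreducible quotient if $k=2$. The Eisenstein series attached to the spherical vector is a non-zero multiple of $\bE$. Hence $\mathcal E_\Phi(\cdot,m)$ is a linear combination of translates $g\bE$ with $g\in G(\A_f)$. It suffices to find $\Phi_f$ such that $P(\mathcal E_\Phi(\cdot,m))\neq0$.

The group $T(F)$ acts simply transitively on $B(F)\backslash G(F)$. Unfolding gives, for $\mathrm{Re}(s)>1$,
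$$P\bigl(\mathcal E_\Phi(\cdot,s)\bigr)=|\det g_\infty|^s\int_{\A_{F'}^\times}\Phi(tg_\infty)\,\Omega(t)\,|t|^s\,d^\times t .$$
This is a Tate integral for $F'$. For a suitable $\Phi_f$, its finite part is the Hecke L-function $L(\Omega,s)$. That function is finite and non-zero at $s=m$. This is clear if $m>1$, and for $m=1$ it holds because $\Omega$ is non-trivial by (\ref{eq_parity}).

At a real place, (\ref{eq_parity}) shows that the local integral at $s=m$ is a non-zero multiple of
$$\int_{\R^2}(x+iy)^{2m}(xy)^m\exp(-x^2-y^2)\,\frac{dx\,dy}{|xy|}.$$
The integrand is invariant under rotation through a right angle, so we may integrate over the first quadrant. Use polar coordinates $(r,\theta)$ and put $z=e^{2i\theta}$. The radial integral is positive. The angular integral is a non-zero multiple of $\int(z^2-1)^{m-1}dz$, taken along the upper unit half-circle. By Cauchy's theorem this equals $-\int_{-1}^{1}(z^2-1)^{m-1}dz$, which is non-zero.
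\end{proof}

We now express these periods as integral linear forms on cohomology, uniformly in $\fn$. A class with coefficients in $V$ is called \emph{integral} if it comes from cohomology with coefficients in $\Lambda$. Classes on $Y(1)$ are viewed on $Y(\fn)$ by pull-back.

\begin{prop}\label{prop_cycles}
There exist a finite set $S$ of primes of $F$, a non-zero integer $b$, and an integral class $e\in H^d(Y(1),V)$ satisfying $T_{\fl}e=(1+\Nm(\fl)^{k-1})e$ for all $\fl$, with the following property. For every $\fn$ whose prime factors lie outside $S$ and split in $F'$, there is a linear form $\lambda_{\fn}:H^d(Y(\fn),V)\to\Q$ such that:
\begin{enumerate}
\item\label{cycle_integral} $\lambda_{\fn}$ takes integer values on integral classes;
\item\label{cycle_eis} $\lambda_{\fn}(W_{\fd}e)=\chi(\fd)\,b$ for every $\fd\mid\fn$;
\item\label{cycle_cusp} if $\bff$ is a cuspidal newform of level $\fn$ with $L(\bff\otimes\chi,k/2)=0$, then $\lambda_{\fn}$ vanishes on the eigenspace of $\bff$ in $H^d(Y(\fn),V_{\C})$.
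\end{enumerate}
\end{prop}

\begin{proof}
Let $g$ be as in Lemma \ref{lem_hecke}. Write $F'=F(\delta)$ with $\delta^2\in F$. Choose $S$ to contain the primes dividing $6$ or the conductor of $\chi$, and large enough that for $\fq\notin S$ we have $g_{\fq}\in G(\cO_{F,\fq})$ and the matrix of $\delta$ lies in $\GL_2(\cO_{F,\fq})$. Since $\bE$ has level one, we may assume that $g_{\fq}=1$ for $\fq\notin S$. Put
$$U_T=T(\A_f)\cap gU_0(1)g^{-1}\cap\ker\Omega,\qquad Z=T(F)\backslash T(\A)/U_T .$$
Then $Z$ is a compact abelian Lie group of dimension $d$. We give it a translation invariant orientation. The $T$-invariant linear forms on $V$ form a line. Choose a non-zero one, $v_0$, such that $v_0(g\widehat\Lambda)\subset\widehat{\Z}$.

Let $\fn$ be as in the statement. For $\fq\mid\fn$, the eigenvalues of $\delta$ lie in $\cO_{F,\fq}$ and are distinct modulo $\fq$. So there is $\kappa_{\fq}\in G(\cO_{F,\fq})$ such that $\kappa_{\fq}^{-1}T(F_{\fq})\kappa_{\fq}$ is the diagonal torus. Let $g_{\fn}=g\prod_{\fq\mid\fn}\kappa_{\fq}$. Then $g_{\fn}^{-1}U_Tg_{\fn}\subset U_0(\fn)$. Putting $x_0=g_\infty\cdot(i,\dots,i)$, we obtain a map
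$$j_{\fn}:Z\longrightarrow Y(\fn),\qquad t\longmapsto(t_\infty x_0,\,t_fg_{\fn}).$$
Its source does not depend on $\fn$, and it lifts $j_1:Z\to Y(1)$. The form $v_0$ defines a morphism from $j_{\fn}^*V$ to the constant sheaf $\Q$, and $\Omega$ is a locally constant function $Z\to\{\pm1\}$. We define
$$\lambda_{\fn}(x)=\int_Z\Omega\cdot v_0(j_{\fn}^*x).$$
Along the orbit $z_\tau=iy_\tau$ of the diagonal torus, the invariant component of $(X_\tau-z_\tau Y_\tau)^{k-2}dz_\tau$ is a non-zero multiple of $y_\tau^{k/2}\,dy_\tau/y_\tau$. Hence there is a constant $\beta\neq0$ such that
\begin{equation}\label{eq_period}
\lambda_{\fn}([\omega_\phi])=\beta\,P(g_{\fn}\phi)\qquad\text{for all }\phi\in M_k(\fn).
\end{equation}
In particular $\lambda_1([\omega_{\bE}])\neq0$. The eigenvalues of $\bE$ are rational, so its eigenspace in $H^d(Y(1),V_{\C})$ is spanned by integral classes. We choose an integral class $e$ in it such that $b:=\lambda_1(e)\neq0$.

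Proof of (\ref{cycle_integral}). For $t_f\in T(\A_f)$ we have $v_0(t_fg_{\fn}\widehat\Lambda)=v_0(g\widehat\Lambda)\subset\widehat{\Z}$. So $v_0$ maps $j_{\fn}^*\Lambda$ to the constant sheaf $\Z$. This also shows that $b\in\Z$.

Proof of (\ref{cycle_eis}). As $e$ has level one, $W_{\fd}e=\eta_{\fd}e$. By the choice of the $\kappa_{\fq}$, we have $g_{\fn}\eta_{\fd}=t_{\fd}g_{\fn}$ for some $t_{\fd}\in T(\A_f)$. Moreover $\Omega(t_{\fd})=\chi(\det\eta_{\fd})=\chi(\fd)$. Thus $j_{\fn}^*(W_{\fd}e)$ is the translate of $j_1^*e$ by $t_{\fd}$. A change of variable in $Z$ gives $\lambda_{\fn}(W_{\fd}e)=\chi(\fd)\lambda_1(e)$.

Proof of (\ref{cycle_cusp}). By (\ref{eq_period}) and Theorem \ref{thm_waldspurger}, we have $\lambda_{\fn}([\omega_{\bff}])=0$. Composing $j_{\fn}$ with a partial conjugation amounts to translating $Z$ by an element of $T(F_\infty)$ of order at most two. So a partial conjugation multiplies $\lambda_{\fn}$ by a sign. We conclude by Lemma \ref{lem_eigenspaces} (\ref{eigen_cusp}).
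\end{proof}

\subsection{A non-vanishing criterion}

Propositions \ref{prop_inclusion} and \ref{prop_cycles} combine as follows.

\begin{thm}\label{thm_hilbert}
There exist a constant $C_1$ and a finite set $S$ of primes of $F$, depending only on $F$, $k$, $\chi$ and $F'$, with the following property. Let $\fn$ be a squarefree ideal satisfying (\ref{eq_star}), whose prime factors lie outside $S$ and split in $F'$. Let $p>C_1$ be a prime which is prime to $\fn$. If a normalised cuspidal newform $\bff\in M_k(\fn,\cO)$ of level $\fn$ is congruent to $\bE_{\fn}$, then
$$L(\bff\otimes\chi,k/2)\neq0 .$$
\end{thm}

\begin{proof}
Take $S$, $b$ and $e$ from Proposition \ref{prop_cycles}, and let $C_1=\max(C_0,2,|b|)$. Let $\fa$ and $\fb$ be as in Proposition \ref{prop_inclusion}. Since $\fn$ is prime to $p$, the class
$$e_{\fn}=\sum_{\fd\mid\fn}\chi(\fd)\,W_{\fd}e$$
lies in $H$. It has the same eigenvalues as $\bE_{\fn}$, so it lies in $H[\fb]$. If $\fn$ has $r$ prime factors, Proposition \ref{prop_cycles} (\ref{cycle_eis}) gives
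$$\lambda_{\fn}(e_{\fn})=2^rb\in\cO^\times .$$
By Proposition \ref{prop_inclusion}, we can write $e_{\fn}=y+\pi y'$ with $y\in H[\fa]$ and $y'\in H$. By Proposition \ref{prop_cycles} (\ref{cycle_integral}), $\lambda_{\fn}(y')\in\cO$. Hence $\lambda_{\fn}(y)\neq0$, and Proposition \ref{prop_cycles} (\ref{cycle_cusp}) gives the result.
\end{proof}

\section{Proof of the main theorem}\label{section_proof}

We return to the notation $K$, $F$, $\chi$ and $R_K$ of the introduction. We regard $\chi$ as a Hecke character of $F$. It satisfies (\ref{eq_parity}). For each prime $p$, congruences refer to an isomorphism $\C\simeq\overline{\Q}_p$, as in \S\ref{subsection_congruences}.

\subsection{Eisenstein newforms and their base change}

The next statement is due to Mazur \cite{Mazur77} for $k=2$. For higher weights see \cite{DummiganFretwell,GabaPopa}. We include the short proof because we need the Atkin--Lehner sign and the coefficient at $p$.

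\begin{prop}\label{prop_newform}
There is a constant $C_2=C_2(k)$ with the following property. Let $a\in\{\pm1\}$, with $a=1$ if $k=2$. Let $N\geq5$ and $p>C_2$ be primes such that $N^{k/2}\equiv a\pmod p$. Then there is a newform $f\in S_k(\Gamma_0(N))$ such that
\begin{equation}\label{eq_congruence_f}
a(f)=a\qquad\text{and}\qquad a_\ell(f)\equiv1+\ell^{k-1}\pmod\pi\quad\text{for all primes }\ell\neq N .
\end{equation}
\end{prop}

\begin{proof}
Let $G_k(z)=\frac12\zeta(1-k)+\sum_{n\geq1}\sigma_{k-1}(n)q^n$. If $p>k+1$, the series
$$h(z)=G_k(z)-aN^{k/2}G_k(Nz)$$
is a holomorphic modular form on $\Gamma_0(N)$ with coefficients in $\Z_p$. It has eigenvalue $1+\ell^{k-1}$ for $T_\ell$ if $\ell\neq N$, and eigenvalue $-a$ for $W_N$. Its constant term at $\infty$ is divisible by $p$. Applying $W_N$, so is its constant term at $0$. Thus $h$ reduces to a non-zero cuspidal eigenform modulo $p$.

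For $p\geq5$, every cusp form of weight $k\geq2$ on $\Gamma_0(N)$ modulo $p$ lifts to $\Z_p$. This follows from base change on the curve of level $\Gamma_0(N)\cap\Gamma(3)$, by taking invariants under $\GL_2(\Z/3\Z)$. The Deligne--Serre lemma \cite[Lemme 6.11]{DeligneSerre} now gives a cuspidal eigenform $f$ for the $T_\ell$ with $\ell\neq N$ and for $W_N$, whose eigenvalues are congruent to those of $h$.

If $f$ were old, $p$ would divide the determinant of $T_2-1-2^{k-1}$ on $S_k(\SL_2(\Z))$. This is a non-zero integer depending only on $k$. So $f$ is new when $p$ is large. Its Atkin--Lehner eigenvalue is $-a$, which means that $a(f)=a$.
\end{proof}

\begin{thm}[Theorem 1.2 of \cite{Dieulefait}]\label{thm_base_change}
Let $f$ be a newform of weight at least two and let $F_0$ be any totally real field. There is a Hilbert newform $f_{F_0}$ over $F_0$ whose Galois representations are the restrictions of those of $f$.
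\end{thm}

By local-global compatibility \cite{Carayol,Taylor}, each local component of $f_{F_0}$ is the base change of the corresponding component of $f$. For our forms $f$, which are special at $N$, the form $f_{F_0}$ is therefore cuspidal. It has trivial central character, and it has level $N\cO_{F_0}$ if $N$ is unramified in $F_0$.

\subsection{Proof of the main theorem: the regular representation}\label{subsection_regular}

We may assume that $F\neq\Q$. Indeed, if $F=\Q$ then $R_K$ has dimension one, and hypothesis (\ref{hyp_frob}) of Theorem \ref{main_thm} says that $\Frob_N$ acts on it by $-a$. Replace $K$ by its compositum with a fixed cyclic cubic field. The eigenvalues of $\Frob_N$ become $-a$ times cube roots of unity, so the hypothesis still holds.

Choose two distinct primes $\ell_1,\ell_2$ which are unramified in $F$, and consider the three totally real quadratic extensions
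$$F(\sqrt{\ell_1}),\qquad F(\sqrt{\ell_2}),\qquad F(\sqrt{\ell_1\ell_2}).$$
Let $C_3$ be larger than $C_2$, than the denominator of $2^{-d}\zeta_F(1-k)$, and than the three constants $C_1$ which Theorem \ref{thm_hilbert} attaches to these extensions. We choose $C\geq C_3$ so large that every prime $N>C$ is unramified in $K$, is prime to $6\ell_1\ell_2$, and lies below no prime in any of the three sets $S$.

If $k\geq4$, the polynomials $x^{k/2}\pm1$ have at least two distinct roots. By a theorem of Siegel \cite{Siegel}, the largest prime factor of their value at an integer $x$ tends to infinity with $x$. So we may also assume that $N^{k/2}\pm1$ has a prime factor greater than $C_3$ for all $N>C$.

Now let $N$ and $a$ be as in Theorem \ref{main_thm}. There is a prime $p>C_3$ dividing $N^{k/2}-a$, by the choice of $C$ if $k\geq4$ and by hypothesis (\ref{hyp_two}) if $k=2$. Let $f$ be any newform satisfying (\ref{eq_congruence_f}). Put $\bff=f_F$ and $\fn=N\cO_F$.

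\begin{lem}\label{lem_congruent}
The ideal $\fn$ satisfies (\ref{eq_star}), and $\bff$ is congruent to $\bE_{\fn}$.
\end{lem}

\begin{proof}
For a prime $\fl$ of $F$, let $n_{\fl}$ be its residue degree over $\Q$. We have
$$\det(1-x\Frob_N\mid R_K)=\prod_{\fq\mid\fn}\bigl(1-\chi(\fq)x^{n_{\fq}}\bigr).$$
By hypothesis, this does not vanish at $x=a$. Hence
\begin{equation}\label{eq_signs}
\chi(\fq)=-a^{n_{\fq}}\qquad\text{and}\qquad\Nm(\fq)^{k/2}\equiv a^{n_{\fq}}=-\chi(\fq)\pmod p
\end{equation}
for all $\fq\mid\fn$. If $k=2$ then $a=1$, so $\chi(\fq)=-1$. This proves (\ref{eq_star}). By (\ref{eq_constant}) and (\ref{eq_signs}), the constant terms of $\bE_{\fn}$ are divisible by $p$.

It remains to compare the Euler factors of $L(\bff,s)$ with those of (\ref{eq_dirichlet}), as power series in $x=\Nm(\fl)^{-s}$. Let $\fl$ lie above a prime $\ell\neq N$, possibly equal to $p$. By (\ref{eq_congruence_f}), the roots $\alpha_\ell,\beta_\ell$ of the Hecke polynomial of $f$ at $\ell$ are congruent to $1$ and $\ell^{k-1}$. So
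$$(1-\alpha_\ell^{n_{\fl}}x)(1-\beta_\ell^{n_{\fl}}x)\equiv(1-x)(1-\Nm(\fl)^{k-1}x)\pmod\pi .$$
At a prime $\fq\mid\fn$, the congruence (\ref{eq_signs}) gives
$$\frac{1+\chi(\fq)\Nm(\fq)^{k/2}x}{(1-x)(1-\Nm(\fq)^{k-1}x)}\equiv\frac1{1-\Nm(\fq)^{k-1}x}\equiv\frac1{1-a^{n_{\fq}}\Nm(\fq)^{k/2-1}x}\pmod\pi .$$
The last expression is the Euler factor of $\bff$ at $\fq$.
\end{proof}

One of $\ell_1$, $\ell_2$ and $\ell_1\ell_2$ is a square modulo $N$. All the primes dividing $\fn$ split in the corresponding extension $F'$. By Lemma \ref{lem_congruent}, Theorem \ref{thm_hilbert} applies, and we obtain
\begin{equation}\label{eq_regular}
L(f\otimes R_K,k/2)=L(\bff\otimes\chi,k/2)\neq0 .
\end{equation}
A Galois conjugate of $f$ satisfies (\ref{eq_congruence_f}) for another isomorphism $\C\simeq\overline{\Q}_p$. None of our constants depends on this isomorphism, so (\ref{eq_regular}) holds for all the conjugates of $f$.

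\subsection{Proof of the main theorem: the general case}\label{subsection_general}

The function $L(f\otimes R_K,s)$ is a product of the L-functions of the constituents of $R_K$. These are not known to be entire, so we must rule out a zero of one factor being cancelled by a pole of another. We use the Heilbronn character, as in Stark \cite{Stark} and Murty--Murty \cite{MurtyMurty}.

Let $\Gamma=\Gal(K/\Q)$ and let $c\in\Gamma$ be complex conjugation, which is central. Consider the pairs $(\Delta,\psi)$, where $\Delta$ is a subgroup of $\Gamma$ containing $c$ and $\psi$ is a one-dimensional character of $\Delta$ with $\psi(c)=\varepsilon$. The field $K^\Delta$ is totally real. By Theorem \ref{thm_base_change}, the function
\begin{equation}\label{eq_entire}
L(f\otimes\Ind_\Delta^\Gamma\psi,s)=L(f_{K^\Delta}\otimes\psi,s)
\end{equation}
is entire.

Every character $\rho$ of $\Gamma$ of sign $\varepsilon$ is an integral linear combination of such characters $\Ind_\Delta^\Gamma\psi$. To see this, take a Brauer decomposition of $\rho$. If a subgroup $\Delta$ occurring in it does not contain $c$, induce first to $\Delta\times\langle c\rangle$, which gives a sum of two one-dimensional characters. Then discard the terms of sign $-\varepsilon$, whose sum is zero. Consequently $L(f\otimes\rho,s)$ is meromorphic on $\C$. Let $\nu(\rho)\in\Z$ be its order at $s=k/2$.

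Define the virtual character
$$\Theta=\sum_\sigma\nu(\sigma)\,\sigma,$$
where $\sigma$ runs through the irreducible characters of $\Gamma$ of sign $\varepsilon$. Since $R_K=\sum_\sigma\sigma(1)\sigma$, the non-vanishing (\ref{eq_regular}) says that $\Theta(1)=\nu(R_K)=0$.

Let $\gamma\in\Gamma$, and let $\Delta$ be the abelian group generated by $\gamma$ and $c$. Let $\psi$ be a one-dimensional character of $\Delta$. If $\psi(c)=-\varepsilon$, its multiplicity in $\Theta|_\Delta$ is zero. If $\psi(c)=\varepsilon$, its multiplicity is $\nu(\Ind_\Delta^\Gamma\psi)$ by Frobenius reciprocity, and this is non-negative because (\ref{eq_entire}) is entire. The sum of all these multiplicities is $\Theta(1)=0$. So they all vanish, and $\Theta(\gamma)=0$.

As $\gamma$ was arbitrary, $\Theta=0$. Hence $\nu(\sigma)=0$ for every $\sigma$, and $\nu(\rho)=0$ for every $\rho$ of sign $\varepsilon$. This completes the proof of Theorem \ref{main_thm}. \qed

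\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor_real}]
Let $K$ be the Galois closure of $F$, which is totally real. For $N$ unramified, the order of $\Frob_N$ in $\Gal(K/\Q)$ is the least common multiple of the residue degrees of $N$ in $F$. If these are all odd, then $-1$ is not an eigenvalue of $\Frob_N$ on $R_K$. Apply Theorem \ref{main_thm} with $a=-1$ and $\rho=\Ind_F^{\Q}1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_BSD}]
The Galois closure of $K$ is a CM field. Apply Theorem \ref{main_thm} to it, with $k=2$, $a=1$ and the primes $N$ whose Frobenius is complex conjugation. Let $A$ be the quotient of $J_0(N)$ attached to the resulting newform $f$. Let $\chi$ be the quadratic character of $K/F$. The representation $\rho=\Ind_F^{\Q}\chi$ is totally odd, and $L(A^K/F,s)$ is the product of the functions $L(f'\otimes\rho,s)$ over the Galois conjugates $f'$ of $f$. So $L(A^K/F,1)\neq0$.

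We now use the theorem of Kolyvagin--Logachev and Zhang \cite[Theorem A]{Zhang}. It applies to a Hilbert newform of parallel weight two and trivial central character whose level is exactly divisible by some prime. If the central value of such a form is non-zero, the associated abelian variety has finite Mordell--Weil and Tate--Shafarevich groups. The form $f_F\otimes\chi$ satisfies these hypotheses, since the primes above $N$ divide its level exactly once. By the isogeny theorem, $A^K$ is isogenous over $F$ to a power of the associated abelian variety. Both finiteness properties are invariant under isogeny.
\end{proof}

\end{document}
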